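\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}

\title[Uniform Decoupling for Convex Curves]{Uniform Decoupling and Discrete Fourier Restriction for Convex Curves in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\ell^2$ decoupling holds in the full range $2\leq p\leq d(d+1)$ for every convex curve in $\R^d$, with a constant independent of the curve. No smoothness is assumed. As a consequence, Vinogradov's mean value estimate holds for the lattice points on any convex curve. The proof is an induction on the dimension which passes from a curve to the cone spanned by its chords.
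\end{abstract}
\maketitle

\section{Introduction and main result}

Suppose that a curve $\g:I\to\R^d$ is divided into arcs. A decoupling inequality for $\g$ is an estimate
\begin{equation}\label{Dec}
\Big\|\sum_j f_j\Big\|_{L^p(\R^d)}\leq C\delta^{-\eps}\Big(\sum_j\|f_j\|_{L^p(\R^d)}^2\Big)^{1/2},
\end{equation}
where the spectrum $\spec f_j=\operatorname{supp}\widehat{f_j}$ lies within distance $\delta$ of the convex hull of the $j$-th arc. Our aim is to prove \eqref{Dec} with a constant that does not depend on $\g$. This is impossible for $p>2$ unless the oscillation of $\g$ is limited, since a curve may visit every point of a large grid. We work with \textit{convex} curves. These are the continuous curves, defined on a compact interval, for which the preimage of every hyperplane has at most $d$ points.

Estimates that are uniform in the curve begin with Sj\"olin \cite{Sjolin}, whose Fourier restriction theorem has one constant for all $C^2$ convex curves in the plane. Fraccaroli removed the smoothness assumption \cite{Fraccaroli}. In higher dimensions, uniform restriction estimates were obtained for polynomial curves of bounded degree by Dendrinos and Wright \cite{DW} and by Stovall \cite{Stovall}. De Dios Pont and Samuelsen \cite{DS} treated the curves $(t,\ldots,t^{d-1},\varphi(t))$ with $\varphi$ analytic and of bounded frequency. A curve in either class, unless it lies in a hyperplane, consists of a bounded number of convex curves.

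The sharp decoupling theorem for the parabola is due to Bourgain and Demeter \cite{BD}. Bourgain, Demeter and Guth \cite{BDG} proved \eqref{Dec} for the moment curve $(t,\ldots,t^d)$ in the optimal range
\begin{equation}\label{Range}
2\leq p\leq d(d+1),
\end{equation}
and deduced the main conjecture in Vinogradov's mean value theorem. Wooley proved that conjecture by efficient congruencing \cite{Wooley3,Wooley}, and a short proof of the decoupling theorem was found by Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}. These arguments use that an arc of length $t$ is an affine copy of the whole curve, with dimensions $t\times t^2\times\cdots\times t^d$. A general convex curve has no such structure.

Uniform decoupling is well understood in the plane. Yang proved it for polynomials of bounded degree \cite{Yang}, and Roy for all convex curves \cite{Roy}. Recently Cushman, Demeter and Wu \cite{CDW} showed that any $N$ points on a strictly convex plane curve have three-fold additive energy $O(N^{3+\eps})$. To our knowledge, no estimate in the range \eqref{Range} was known for general convex curves when $d\geq3$. We prove the following.

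\begin{theorem}\label{Main}
For $d\geq2$ and $\eps>0$ there is a constant $C=C(d,\eps)$ with the following property. Let $\g$ be a convex curve in the unit ball of $\R^d$, and let $0<\delta\leq1/2$. Let $I_1,\ldots,I_N$ be closed parameter intervals with disjoint interiors, such that each set $\conv\g(I_j)$ contains a ball of radius $2\delta$. Then \eqref{Dec} holds in the range \eqref{Range} for all Schwartz functions $f_j$ with
\[
\spec f_j\subset\conv\g(I_j)+B(0,\delta).
\]
\end{theorem}

The arcs may have very different sizes and shapes. For the moment curve and intervals of length about $\delta^{1/d}$ this is the theorem of \cite{BDG}, so the range of $p$ cannot be enlarged. We do not use that theorem, and hence obtain another proof of it.

The corresponding discrete restriction estimate is a mean value theorem which needs no algebraic structure.

\begin{corollary}\label{Lattice}
Let $R\geq2$, and let $A\subset\Z^d\cap B(0,R)$ be a set of $N$ points on a convex curve. Then for $p\geq2$ and all complex numbers $b_y$,
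\[
\Big\|\sum_{y\in A}b_ye^{2\pi i x\cdot y}\Big\|_{L^p([0,1]^d)}\leq C(d,\eps)R^\eps\Big(1+N^{\frac12-\frac{d(d+1)}{2p}}\Big)\Big(\sum_{y\in A}|b_y|^2\Big)^{1/2}.
\]
In particular, the equation $y_1+\cdots+y_s=y_{s+1}+\cdots+y_{2s}$ has at most
\[
C(d,s,\eps)R^\eps\big(N^s+N^{2s-d(d+1)/2}\big)
\]
solutions in $A$.
\end{corollary}

\begin{corollary}\label{Sequences}
Let $2\leq N\leq R$, and let $a_1,\ldots,a_N$ be integers in $[-R,R]$ whose forward differences of order $d$ are positive. If $s\geq d(d+1)/2$, then the equation
\[
a_{n_1}+\cdots+a_{n_s}=a_{m_1}+\cdots+a_{m_s}
\]
has at most $C(d,s,\eps)R^\eps N^{2s-d}$ solutions.
\end{corollary}

The sequence $a_n=n^d$ shows that the exponent $2s-d$ is optimal. Earlier sumset and energy bounds for higher convex sequences \cite{HRR,BHR} use a number of summands exponential in $d$. Those results, like that of \cite{CDW}, put no restriction on the size of the numbers. We do not prove that $R^\eps$ can be replaced by $N^\eps$, so the corollaries are sharp when $R$ is at most a power of $N$.

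Theorem \ref{Main} will follow from a statement about sequences of convex sets, which is better suited to induction. Let $\pi_l$ be the projection onto the first $l$ coordinates, and put
\[
\Delta_l(y_0,\ldots,y_l)=\det\begin{pmatrix}1&\cdots&1\\ \pi_ly_0&\cdots&\pi_ly_l\end{pmatrix},\qquad 1\leq l\leq d.
\]
Let $\Omega_1,\ldots,\Omega_N$ be non-empty compact convex subsets of $\R^d$. A \textit{transversal} is a sequence of points $y_j\in\Omega_{i_j}$ with $i_0<i_1<\cdots$. For $0<\delta\leq1/2$, the sets form a \textit{$\delta$-chain} if they lie in $B(0,\delta^{-1})$ and
\[
\Delta_l(y_0,\ldots,y_l)\geq\delta
\]
for all $1\leq l\leq d$ and all transversals $y_0,\ldots,y_l$. A \textit{chain} is a $\delta$-chain for some $\delta$.

\begin{theorem}\label{ChainThm}
Let $d\geq1$ and $\eps>0$. There is a constant $C=C(d,\eps)$ such that \eqref{Dec} holds in the range \eqref{Range} for every $\delta$-chain $\Omega_1,\ldots,\Omega_N$ in $\R^d$ and all Schwartz functions with $\spec f_j\subset\Omega_j$.
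\end{theorem}

In the proof we collect the $f_j$ into consecutive groups, with sums $f_I$, and use two facts.
\begin{enumerate}[i)]
\item Chords from $d$ separated parts of a chain are transverse. This reduces the problem to counting, at each point, the groups for which $|f_I|$ is large.
\item The off-diagonal part of $|f_I|^2$ is the real part of a function whose spectrum lies in the convex cone spanned by the chords of $I$. These cones lie over a chain in $\R^{d-1}$, so they decouple in $L^{d(d-1)}$ by induction.
\end{enumerate}
When $d\geq4$ the exponent in ii) is too large, since $|f_I|^2$ is only controlled in $L^{d(d+1)/2}$. We overcome this by composing with $z/(1+z)$. This removes the large values, and it keeps the spectrum inside the cone.

Several ingredients come from earlier work. Step i) is the method of Bourgain and Guth \cite{BG}, which Ham and Lee applied to curves \cite{HL}. Studying the spectrum of a square function is the high--low method of Guth, Maldague and Wang \cite{GMW}, and the planar results \cite{Roy,CDW} are the closest precedents for step ii). An induction that alternates between curves and cones was used for the moment curve by Maldague \cite{Maldague} and by Guth and Maldague \cite{GM}. We pass from curves to cones by the iteration of Pramanik and Seeger \cite{PS}. Truncation by a M\"obius map is familiar from the complex proof of Kolmogorov's theorem on conjugate functions.

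\subsection{Structure of the paper}
Section \ref{Chains} contains the geometry of chains. In Section \ref{Decomposition} we decompose a chain in two ways, first to reduce to bounded functions and then to pass from chains to cones. Step i) is carried out in Section \ref{Geometric}. In Section \ref{Final} we carry out step ii), close the induction, and deduce the results stated above.

Throughout, $D=d(d+1)/2$ and $0<\eps<1$, and balls are closed. From now on $C$ and $c$ denote positive constants depending only on $d$, while constants implied by $\lesssim$ may also depend on $\eps$. Since $\eps$ is arbitrary, a loss of $\delta^{-C\eps}$ is as good as $\delta^{-\eps}$. For a set $J$ of indices we write
\[
K(J)=\conv\bigcup_{i\in J}\Omega_i,\qquad f_J=\sum_{i\in J}f_i,\qquad E(J)=\sum_{i\in J}\|f_i\|_2^2.
\]
The notation $I<J$ means that every index of $I$ precedes every index of $J$.

\section{Properties of chains}\label{Chains}

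We begin with some consequences of the definition. The first coordinates of the members of a $\delta$-chain are $\delta$-separated. Hence the $f_i$ are orthogonal and $N\leq3\delta^{-2}$. In particular, we may always assume that $\delta$ is small in terms of $d$ and $\eps$. A subsequence of a $\delta$-chain is a $\delta$-chain. So is $K(J_1),\ldots,K(J_r)$ whenever $J_1<\cdots<J_r$, because $\Delta_l$ is affine in each argument.

We call a $\delta$-chain \textit{solid} if every member contains a ball of radius $\delta$. For a large $C$, the $\delta^C$-neighbourhoods of the members of a $\delta$-chain form a solid $\delta^C$-chain. It is therefore enough to prove decoupling for solid chains.

An affine map whose linear part is lower triangular with positive diagonal multiplies each $\Delta_l$ by a positive number, so it preserves chains. By John's theorem and the Cholesky factorization, such a map takes any given convex body to a subset of $B(0,1)$ of volume at least $c$. We call this \textit{normalizing} the body. We also recall that a convex subset of $B(0,1)$ containing no ball of radius $t$ has volume at most $Ct$.

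The first lemma is a quantitative form of Fekete's criterion for total positivity.

\begin{lemma}\label{Chords}
Let $z_0,\ldots,z_m$ be a transversal of a $\delta$-chain, let $v_j=z_j-z_{j-1}$, and let $1\leq l\leq d$.
\begin{enumerate}[i)]
\item If $j_1<\cdots<j_l$, then $\det(\pi_lv_{j_1},\ldots,\pi_lv_{j_l})\geq\delta^C$.
\item A linear form in the first $l$ coordinates changes sign at most $l-1$ times along $v_1,\ldots,v_m$, zeros being ignored.
\end{enumerate}
\end{lemma}
\begin{proof}
For i), we delete the points which are not endpoints of the chosen differences, so that $m<2l$. For a set $S$ of $k\leq d$ indices, let $[S]$ be the determinant of the vectors $\pi_kv_j$, $j\in S$, in increasing order. Always $|[S]|\leq\delta^{-C}$. If $S$ is an interval, then $[S]$ is a value of $\Delta_k$, so $[S]\geq\delta$.

Otherwise, let $a=\min S$, $b=\max S$ and $M=S\setminus\{a,b\}$, and choose $j\notin S$ with $a<j<b$. The three-term Pl\"ucker relation reads
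\[
[S]\,[M\cup\{j\}]=[M\cup\{a,j\}]\,[M\cup\{b\}]+[M\cup\{j,b\}]\,[M\cup\{a\}].
\]
Every set here other than $S$ has either fewer elements than $S$, or equally many and a smaller diameter. Part i) follows by induction on these two quantities, in a bounded number of steps.

For ii), any $l+1$ of the vectors $\pi_lv_j$ satisfy a linear relation whose coefficients alternate strictly in sign, by Cramer's rule and i). Hence a linear form cannot alternate strictly in sign on them.
\end{proof}

Applying ii) to the coordinates, we see that a transversal splits into at most $C$ consecutive \textit{runs}, along each of which every coordinate is monotone. In particular, a transversal in $B(0,1)$ satisfies
\begin{equation}\label{Length}
\sum_j|z_j-z_{j-1}|\leq C.
\end{equation}

A \textit{chord} of an index set $I$ is a vector $u=y'-y$, where $y\in\Omega_i$, $y'\in\Omega_{i'}$ and $i<i'$ are in $I$. It satisfies $\delta\leq u_1\leq|u|\leq2\delta^{-1}$. Let $K'(I)\subset\R^{d-1}$ be the convex hull of the slopes $(u_2,\ldots,u_d)/u_1$ of all chords of $I$.

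\begin{lemma}\label{Derived}
Consider a $\delta$-chain in $\R^d$, $d\geq2$, and index sets $I_1<\cdots<I_r$ with at least two elements each. Then $K'(I_1),\ldots,K'(I_r)$ is a $\delta^C$-chain in $\R^{d-1}$.
\end{lemma}
\begin{proof}
Let $l\leq d-1$, and let $u^0,\ldots,u^l$ be chords of distinct sets $I_m$, in order. The value of $\Delta_l$ on their slopes is
\[
\frac{\det(\pi_{l+1}u^0,\ldots,\pi_{l+1}u^l)}{u_1^0\cdots u_1^l}.
\]
The endpoints of the chords form a transversal, so this is at least $\delta^C$ by Lemma \ref{Chords}. The bound passes to convex hulls. All slopes have length at most $2\delta^{-2}$.
\end{proof}

The next lemma allows us to enlarge members of a chain when large members lie between them.

\begin{lemma}\label{Buffer}
Let $\Omega_1,\ldots,\Omega_n$ be a subsequence of a chain, and let $T_1,\ldots,T_n$ be compact convex sets with $B(0,\eta)\subset T_j=-T_j$, where $\eta>0$. Assume that for each $j<n$ and each $T\in\{T_j,T_{j+1}\}$, some member of the chain strictly between $\Omega_j$ and $\Omega_{j+1}$ contains a translate of $2T$. Then $\Delta_l\geq\eta^l$ on the transversals of the sets $\Omega_j+T_j$, for $1\leq l\leq d$.
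\end{lemma}
\begin{proof}
Let $\Lambda$ be an affine function of the first $l$ coordinates with $|\nabla\Lambda|=1$. We claim that $\{|\Lambda|<\eta\}$ meets at most $l$ of the sets $\Omega_j+T_j$.

Suppose that it meets $l+1$ of them, and put $h_j=\max_{v\in T_j}\nabla\Lambda\cdot v\geq\eta$. For each of these $l+1$ indices there is $y_j\in\Omega_j$ with $|\Lambda(y_j)|<2h_j$. On the other hand, every translate of $2T_j$ has a point where $|\Lambda|\geq2h_j$. Thus, if $j<j'$ are successive among these indices, some member between $\Omega_j$ and $\Omega_{j'}$ has a point $z$ with $|\Lambda(z)|\geq2\max(h_j,h_{j'})$. The numbers $\Lambda(z)-\Lambda(y_j)$ and $\Lambda(y_{j'})-\Lambda(z)$ then have opposite signs. We obtain a transversal with $l$ sign changes, contrary to Lemma \ref{Chords}. This proves the claim.

Now let $x_0,\ldots,x_l$ be a transversal of the enlarged sets. By the claim, each $\pi_lx_j$ has distance at least $\eta$ from every hyperplane of $\R^l$ containing the others. Hence $|\Delta_l(x_0,\ldots,x_l)|\geq\eta^l$. The enlarged sets are connected and contain the original ones, so the sign is positive.
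\end{proof}

\section{Decomposition}\label{Decomposition}

Our first goal is to reduce Theorem \ref{ChainThm} to bounded functions. This requires smooth Fourier projections onto the members of the chain. The following decomposition makes room for them.

\begin{lemma}\label{Dilate}
Let $\Omega_1,\ldots,\Omega_N$ be a solid $\delta$-chain, and let $T_i=c\delta^\eps(\Omega_i-\Omega_i)$ with $c$ small. The indices can be partitioned into $\lesssim\log(1/\delta)$ classes, in each of which the sets $\Omega_i+T_i$ form a $\delta^C$-chain.
\end{lemma}
\begin{proof}
Call an interval $J$ of $3^k$ indices, $k\geq1$, \textit{good} if both of its outer thirds $J'$ satisfy $|K(J')|\geq\delta^\eps|K(J)|$. If $J$ is not good, we can pass to an outer third and reduce the volume by the factor $\delta^\eps$. All these volumes lie between $\delta^C$ and $\delta^{-C}$. Hence every interval of $m=3^{\lceil C/\eps\rceil}$ indices contains a good interval, provided $C$ is large.

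Let $J$ be good, and let $i$ be in its middle third. After normalizing $K(J)$, the hull of each outer third contains a ball of radius at least $\delta^\eps/C$, while $\Omega_i-\Omega_i\subset B(0,2)$. So both hulls contain a translate of $2T_i$.

Choose one such index $i$ in each of $\lfloor N/m\rfloor$ disjoint intervals of length $m$. The chosen sets $\Omega_i$ and the hulls of the corresponding outer thirds form a chain. By Lemma \ref{Buffer} with $\eta=c\delta^2$, the chosen sets $\Omega_i+T_i$ form a $\delta^C$-chain. Remove the chosen indices and repeat. After at most $Cm\log(1/\delta)$ rounds fewer than $m$ indices remain, and we put each of them in a class of its own.
\end{proof}

\begin{prop}\label{Bounded}
To prove Theorem \ref{ChainThm} in dimension $d\geq2$, it suffices to show that for every $\eps$,
\begin{equation}\label{BoundedEst}
\Big\|\sum_{i=1}^Nf_i\Big\|_{2D}^{2D}\lesssim\delta^{-\eps}N^{D-1}\sum_{i=1}^N\|f_i\|_2^2
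\end{equation}
for all $\delta$-chains and all Schwartz functions with $\spec f_i\subset\Omega_i$ and $\|f_i\|_\infty\leq1$.
\end{prop}
\begin{proof}
We may assume that the chain is solid. Let $J$ be a set of $n$ indices from one class of Lemma \ref{Dilate}. Choose smooth functions $0\leq\chi_i\leq1$ which equal $1$ on $\Omega_i$, are supported in $\Omega_i+T_i$, and satisfy $\|\chi_i^\vee\|_1\lesssim\delta^{-C\eps}$. They are obtained by normalizing $\Omega_i$ and mollifying at a scale comparable to $\delta^\eps$. Consider the operator
\[
\mathcal Tu=\sum_{i\in J}\chi_i^\vee*u_i,
\]
acting on functions $u=(u_i)$ on $\R^d\times J$. Its norm is at most $1$ on $L^2$, since the $\chi_i$ have disjoint supports, and it is $\lesssim\delta^{-C}$ on $L^\infty$. Applying \eqref{BoundedEst} to the chain $(\Omega_i+T_i)_{i\in J}$ gives
\[
\|\mathcal T\mathbf 1_F\|_{2D}\lesssim\delta^{-C\eps}n^{\frac12-\frac1{2D}}|F|^{\frac1{2D}}
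\]
for bounded measurable sets $F\subset\R^d\times J$, and hence for all sets of finite measure.

Marcinkiewicz interpolation with the $L^\infty$ bound shows that $\mathcal T$ has norm $\lesssim\delta^{-C\eps}n^{\frac12-\frac1{2D}}$ on $L^{2D+\eps}$. We interpolate this with the $L^2$ bound and take $u_i=f_i$. For $2\leq p\leq2D$ the result is
\[
\|f_J\|_p\lesssim\delta^{-C\eps}n^{\frac12-\frac1p}\Big(\sum_{i\in J}\|f_i\|_p^p\Big)^{1/p}.
\]
This is \eqref{Dec} for $f_J$ when the norms $\|f_i\|_p$, $i\in J$, agree up to a factor $2$. The functions with norm below $N^{-1}\max_i\|f_i\|_p$ are handled by the triangle inequality. The others fall into $\lesssim\log^2(1/\delta)$ such sets $J$.
\end{proof}

Our second goal is to lift decoupling from a chain to the cone over it. We follow \cite{PS}, but measure the progress of the iteration by the volume of the convex hull.

\begin{prop}\label{Cone}
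Let $d\geq2$ and $q=d(d-1)$, and assume Theorem \ref{ChainThm} in dimension $d-1$. Let $\Omega_1,\ldots,\Omega_N$ be a $\delta$-chain in $\R^{d-1}$. If $H_i$ are Schwartz functions on $\R^d$ with
\[
\spec H_i\subset\{(t,ty):\ \delta\leq t\leq\delta^{-1},\ y\in\Omega_i\},
\]
then
\[
\Big\|\sum_iH_i\Big\|_q\lesssim\delta^{-\eps}\Big(\sum_i\|H_i\|_q^2\Big)^{1/2}.
\]
\end{prop}
\begin{proof}
We may assume that the chain is solid. Put $\kappa=\delta^\eps$. A smooth partition of unity divides the range of $t$ into $\lesssim\kappa^{-1}\log(1/\delta)$ intervals $[a,(1+\kappa)a]$, and the corresponding multipliers are uniformly bounded on $L^q$. At the cost of a factor $\delta^{-C\eps}$, and after a dilation, we may thus assume $1\leq t\leq1+\kappa$.

Let $J$ be an interval of indices, and normalize $K(J)$ by a map $y\mapsto Ly+b$. On the cone this is the linear map $(t,\xi)\mapsto(t,L\xi+tb)$, which does not affect decoupling constants. From left to right, cut $J$ into minimal intervals whose hulls contain a ball of radius $2\kappa$. We call them blocks. There may be a remainder, whose hull contains no such ball. By Lemma \ref{Buffer}, the sets $K(J')+B(0,\kappa)$ form a $\kappa^d$-chain as $J'$ runs over the even-numbered blocks. The same is true for the odd-numbered blocks.

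We have $|ty-y|\leq\kappa$ for $y\in K(J)$. Hence, for each fixed $x_1$, the function $H_{J'}(x_1,\cdot)$ has spectrum in $K(J')+B(0,\kappa)$. Apply Theorem \ref{ChainThm} in $\R^{d-1}$ to these functions, integrate in $x_1$, and use Minkowski's inequality. Finally, split off the last index of each block by the triangle inequality. We obtain a partition of $J$ into intervals $J''$ such that
\[
\|H_J\|_q\lesssim\kappa^{-\eps}\Big(\sum_{J''}\|H_{J''}\|_q^2\Big)^{1/2}.
\]
By minimality, each $J''$ is a single index or satisfies $|K(J'')|\leq C\kappa|K(J)|$.

All volumes lie between $\delta^C$ and $\delta^{-C}$. After at most $C/\eps$ repetitions only single indices are left, and the accumulated constant is $\lesssim\kappa^{-C}=\delta^{-C\eps}$.
\end{proof}

\section{The Geometric Inequality}\label{Geometric}

For the moment curve, transversality of chords comes from the Vandermonde determinant. For a chain we obtain it by counting sign changes. Given points $y_i$, we say that a set $J$ of indices is \textit{$\kappa$-wide} if every linear form of norm $1$ has oscillation at least $\kappa$ on $\{y_i:i\in J\}$.

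\begin{lemma}\label{Transverse}
Let $(y_i)$ be a transversal of a chain. Assume that it lies in $B(0,1)$ and that every coordinate is monotone along it. Let
\[
W_0<J_1<W_1<\cdots<J_d<W_d
\]
be $\kappa$-wide sets of indices. If $u^j=y_{i_j'}-y_{i_j}$ with $i_j,i_j'\in J_j$, then
\begin{equation}\label{GeoIneq}
|u^1+\cdots+u^d|\geq c\kappa\max_j|u^j|.
\end{equation}
\end{lemma}
\begin{proof}
By monotonicity, there is a linear form $\sigma(v)=\sum_l\pm v_l$ which equals the $\ell^1$ norm on all forward differences $v=y_{i'}-y_i$, $i<i'$. Write $u^j=\alpha_jw^j$, where $w^j$ is a forward difference within $J_j$ and $\alpha_j\in\{0,1,-1\}$. Put $\beta=\kappa/(3\sqrt d)$.

Let $\Lambda$ be a linear form of norm $1$. Each $W_j$ has a forward difference $v^j$ with $|\Lambda(v^j)|\geq\kappa>\beta\sigma(v^j)$. Suppose that $|\Lambda(w^j)|<\beta\sigma(w^j)$ for all $j$. Then the product $(\Lambda-\beta\sigma)(\Lambda+\beta\sigma)$ changes sign $2d$ times along $v^0,w^1,v^1,\ldots,w^d,v^d$. One of the two factors changes sign at least $d$ times, contrary to Lemma \ref{Chords}.

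Thus $|\Lambda(w^j)|\geq\beta|w^j|$ for some $j$. As $\Lambda$ was arbitrary, the matrix with columns $w^j/|w^j|$ has least singular value at least $\beta$. This gives \eqref{GeoIneq}.
\end{proof}

We combine this with the broad--narrow argument of \cite{BG}. Put
\[
\tau=\frac{d+1}{d},\qquad\text{so that}\qquad\frac{2D}{\tau}=d^2.
\]

\begin{prop}\label{Step}
Let $J$ be a set of indices of a solid chain in $\R^d$, $d\geq2$, and let $0<\rho\leq\kappa<1$. There are a set $J_0\subset J$ with $\#J_0\leq C/\rho$, and two partitions $\mathcal J$ and $\mathcal I$ of $J\setminus J_0$, with the following properties.
\begin{enumerate}[i)]
\item Every $J'\in\mathcal J$ satisfies $|K(J')|\leq C\kappa|K(J)|$.
\item The partition $\mathcal I$ has at most $C/\rho$ members, which are totally ordered by $<$. Every $I\in\mathcal I$ satisfies $|K(I)|\leq C\rho|K(J)|$.
\item For all Schwartz functions with $\spec f_i\subset\Omega_i$,
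\[
\|f_{J\setminus J_0}\|_{2D}^{2D}\leq C\sum_{J'\in\mathcal J}\|f_{J'}\|_{2D}^{2D}+C\kappa^{-C}\int_{\R^d}\Big(\sum_{I\in\mathcal I}|f_I|^\tau\Big)^{d^2}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Normalizing $K(J)$ does not affect the statement. Let $J_0$ consist of the indices for which $\Omega_i$ has diameter greater than $\rho$. In each of these sets we can choose a point at distance more than $\rho/2$ from the point chosen before. Hence $\#J_0\leq C/\rho$ by \eqref{Length}.

For the remaining indices fix points $y_i\in\Omega_i$, and split this transversal into at most $C$ runs. It suffices to treat one run. Let $\sigma$ be the linear form from the proof of Lemma \ref{Transverse}. Take $\mathcal I$ to consist of the non-empty sets
\[
\{i:\ m\rho\leq\sigma(y_i)<(m+1)\rho\},\qquad m\in\Z.
\]
For $I\in\mathcal I$, let $y_I$ be one of the points $y_i$ with $i\in I$. Then $K(I)\subset B(y_I,2\rho)$, and ii) follows.

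From left to right, group the members of $\mathcal I$ into minimal $\kappa$-wide blocks, followed possibly by one block which is not $\kappa$-wide. There are at most $C/\kappa$ blocks, since $\sigma$ increases by at least $\kappa$ along each wide one. Let $\mathcal J$ be obtained by dividing each block into its last member of $\mathcal I$ and the rest. The rest is not $\kappa$-wide, so its hull lies in a slab of width $\kappa+2\rho$. This proves i).

For iii), fix $x$ and let $\mu$ be the maximum of $|f_B(x)|$ over all blocks $B$. Call $B$ significant if $|f_B(x)|\geq\kappa\mu$. If at most $2d+2$ blocks are significant, the sum over the run is at most $C\mu$ in modulus. Such points are accounted for by the first term in iii). Otherwise there are $d$ significant blocks $J_1,\ldots,J_d$ placed as in Lemma \ref{Transverse}, and the sum is at most
\[
C\kappa^{-2}\prod_{j=1}^d|f_{J_j}(x)|^{1/d}.
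\]
There are at most $C\kappa^{-d}$ such tuples. It therefore remains to prove, for each of them, that
\begin{equation}\label{Multi}
\int\prod_{j=1}^d|f_{J_j}|^{d+1}\leq C\kappa^{-C}\int\Big(\sum_{I\in\mathcal I}|f_I|^\tau\Big)^{d^2}.
\end{equation}

Fix a Schwartz function $w$ with spectrum in $B(0,1)$ and $|w|\geq1$ on $[-\frac12,\frac12]^d$. Tile $\R^d$ by cubes $Q$ of side $1/\rho$ and centre $x_Q$, and let $w_Q(x)=w(\rho(x-x_Q))$. For fixed $Q$, put
\[
a_I=\|w_Qf_I\|_\infty,\qquad F_I=a_I^{-1}w_Q^2f_I,
\]
with $F_I=0$ if $a_I=0$. Then $|F_I|\leq|w_Q|$ and $\spec F_I\subset B(y_I,4\rho)$.

Consider the products $F_{I_1}\cdots F_{I_d}$ with $I_j\subset J_j$. If the spectra of the products for $(I_j)$ and $(I_j')$ meet, then $|\sum_j(y_{I_j}-y_{I_j'})|\leq C\rho$. By \eqref{GeoIneq}, $|y_{I_j}-y_{I_j'}|\leq C\rho/\kappa$ for every $j$. So each spectrum meets at most $C\kappa^{-d}$ others. By Plancherel's theorem, the multilinear map
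\[
(b^1,\ldots,b^d)\longmapsto\prod_{j=1}^d\sum_{I\subset J_j}b^j_IF_I
\]
has norm at most $C\kappa^{-d/2}|Q|^{1/2}$ from $(\ell^2)^d$ to $L^2$. Its norm from $(\ell^1)^d$ to $L^\infty$ is at most $C$. We interpolate to get a bound from $(\ell^\tau)^d$ to $L^{d+1}$, and take $b^j_I=a_I$. This gives
\[
\int_Q\prod_{j=1}^d|f_{J_j}|^{d+1}\leq C\kappa^{-C}|Q|\Big(\sum_Ia_I^\tau\Big)^{d^2}.
\]
Bernstein's inequality gives $a_I^\tau\leq C|Q|^{-1}\int|w_Qf_I|^\tau$. By H\"older's inequality, the right-hand side above is thus at most
\[
C\kappa^{-C}\int|w_Q|^\tau\Big(\sum_I|f_I|^\tau\Big)^{d^2}.
\]
Summing over $Q$ proves \eqref{Multi}.
\end{proof}

\section{Decoupling and Discrete Restriction}\label{Final}

To estimate the integral in Proposition \ref{Step}, we must control how many of the $f_I$ can be large at the same point. This is where the induction on the dimension enters.

\begin{lemma}\label{Overlap}
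Let $d\geq2$, and assume Theorem \ref{ChainThm} in dimension $d-1$. Consider a $\delta$-chain in $\R^d$ and Schwartz functions with $\spec f_i\subset\Omega_i$ and $\|f_i\|_\infty\leq1$. Let $I_1<\cdots<I_r$ be non-empty index sets with at most $n$ elements each. For $h\geq(12rn)^{1/2}$, put
\[
\nu_h(x)=\#\{m:\ |f_{I_m}(x)|\geq h\}.
\]
Then
\[
h^{2D}\int_{\R^d}\nu_h^{d^2}\lesssim\delta^{-\eps}r^{D-1}\sum_{m=1}^r\Big(\|f_{I_m}\|_{2D}^{2D}+n^{D-1}E(I_m)\Big).
\]
\end{lemma}
\begin{proof}
Sets with one element do not contribute to $\nu_h$, so we discard them. Define
\[
S_m=\sum_{i\in I_m}|f_i|^2,\qquad z_m=\frac{2}{h^2}\sum_{\substack{i,i'\in I_m\\ i<i'}}f_{i'}\overline{f_i}.
\]
Then $h^2\re z_m=|f_{I_m}|^2-S_m$ and $0\leq S_m\leq n$. Therefore
\begin{equation}\label{RealPart}
\re z_m\geq-\frac1{12r}\ \text{ everywhere},\qquad\re z_m\geq\frac{11}{12}\ \text{ where }|f_{I_m}|\geq h.
\end{equation}
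The spectrum of $z_m$ consists of chords of $I_m$, so it lies in
\[
\Gamma_m=\{(t,ty):\ t\geq\delta,\ y\in K'(I_m)\}.
\]
Since $K'(I_m)$ is convex, the closed set $\Gamma_m$ satisfies $\Gamma_m+\Gamma_m\subset\Gamma_m$. It lies in the half-space $\{\xi_1>0\}$, so the theorem of M.~Riesz on conjugate functions gives
\[
h^{2D}\|z_m\|_D^D\leq Ch^{2D}\|\re z_m\|_D^D\leq C\Big(\|f_{I_m}\|_{2D}^{2D}+n^{D-1}E(I_m)\Big).
\]
It is therefore enough to prove that
\begin{equation}\label{OverlapGoal}
\int\nu_h^{d^2}\lesssim\delta^{-C\eps}r^{D-1}\sum_m\|z_m\|_D^D.
\end{equation}

Suppose first that $d=2$, so that $D=3$. By \eqref{RealPart} we have $\nu_h\leq2|\sum_mz_m|$. By Lemma \ref{Derived}, the sets $\Gamma_m$ lie in disjoint sectors. The Fourier projections $P_m$ onto these sectors are mutually orthogonal. Each is a product of two half-plane projections, so they are uniformly bounded on $L^b$ for $1<b<\infty$. The map $(u_m)\mapsto\sum_mP_mu_m$ thus has norm at most $1$ on $\ell^2L^2$, and at most $C_br$ on $\ell^bL^b$. Interpolating with $b$ large, we get
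\[
\Big\|\sum_mz_m\Big\|_3^3\lesssim r^{1+\eps}\sum_m\|z_m\|_3^3.
\]
Since $\nu_h^4\leq r\nu_h^3$ and $r\leq3\delta^{-2}$, this proves \eqref{OverlapGoal}.

Now let $d\geq3$, so that $q=d(d-1)\geq D$. Put
\[
G_m=\frac{z_m}{1+z_m}.
\]
By \eqref{RealPart}, this is a Schwartz function with $|G_m|\leq C\min(1,|z_m|)$. Consequently
\begin{equation}\label{Truncation}
\|G_m\|_q^q\leq C\|z_m\|_D^D.
\end{equation}
The values of $z_m$ lie in a compact subset of $\{\re z>-1\}$. So for large $M$ the series
\[
G_m=z_m\sum_{k\geq0}\frac{(M-z_m)^k}{(M+1)^{k+1}}
\]
converges in $L^2$. Every positive power of $z_m$ has spectrum in $\Gamma_m$. Hence $\spec G_m\subset\Gamma_m$.

For $\re z>-1$ we have $\re\frac z{1+z}\geq\frac{\re z}{1+\re z}$. By \eqref{RealPart}, it follows that $\re G_m\geq-1/(11r)$ everywhere, and that $\re G_m\geq11/23$ where $|f_{I_m}|\geq h$.

Next we remove the very high frequencies. Bernstein's inequality gives
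\[
\|\partial_1G_m\|_\infty\leq C\|\partial_1z_m\|_\infty\leq\delta^{-C}.
\]
Fix a smooth function $\phi$ supported in $[-1,1]$ with $\phi(0)=1$, and define $H_m$ by $\widehat{H_m}(\xi)=\phi(\delta^{C_1}\xi_1)\widehat{G_m}(\xi)$. If $C_1=C_1(d)$ is large, then
\[
\|H_m-G_m\|_\infty\leq C\delta^{C_1}\|\partial_1G_m\|_\infty\leq\frac1{11r}.
\]
At every point where $\nu_h\geq1$ we now have
\[
\re\sum_mH_m\geq\frac{11}{23}\nu_h-\frac2{11}\geq\frac{\nu_h}4.
\]

By Lemma \ref{Derived}, Proposition \ref{Cone} applies to the functions $H_m$, with $\delta^C$ in place of $\delta$. Moreover $\|H_m\|_q\leq C\|G_m\|_q$. Using H\"older's inequality and \eqref{Truncation}, we find
\[
\int\nu_h^q\lesssim\delta^{-C\eps}\Big(\sum_m\|H_m\|_q^2\Big)^{q/2}\lesssim\delta^{-C\eps}r^{\frac q2-1}\sum_m\|z_m\|_D^D.
\]
Finally, $\nu_h^{d^2}\leq r^d\nu_h^q$ and $d+q/2=D$. This proves \eqref{OverlapGoal}.
\end{proof}

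\begin{proof}[Proof of Theorem \ref{ChainThm}]
For $d=1$ the theorem is Plancherel's identity. Let $d\geq2$, and assume the theorem in dimension $d-1$. By Proposition \ref{Bounded} it suffices to prove \eqref{BoundedEst}, and we may assume that the chain is solid. Fix the chain and the functions $f_i$, with $\|f_i\|_\infty\leq1$.

For $v>0$, let $A(v)\geq0$ be the least constant such that
\[
\|f_J\|_{2D}^{2D}\leq A(v)(\#J)^{D-1}E(J)
\]
for all non-empty index sets $J$ with $|K(J)|\leq v$. The function $A$ is finite and non-decreasing, and it vanishes for $v<\delta^C$. We must show that $A(\delta^{-C})\lesssim\delta^{-C\eps}$. Put
\[
\rho=\delta^\eps,\qquad\kappa=\delta^{\eps^2}.
\]
We claim that
\begin{equation}\label{Recursion}
A(v)\lesssim A(C\kappa v)+\delta^{-C\eps^2}A(C\rho v)+\delta^{-C\eps}.
\end{equation}

Let $|K(J)|\leq v$, write $X=(\#J)^{D-1}E(J)$, and apply Proposition \ref{Step}. Since $\|f_{J_0}\|_\infty\leq C/\rho$, we have $\|f_{J_0}\|_{2D}^{2D}\lesssim\rho^{-C}X$. The definition of $A$ gives
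\[
\sum_{J'\in\mathcal J}\|f_{J'}\|_{2D}^{2D}\leq A(C\kappa v)X.
\]

For the remaining term, divide $\mathcal I$ into $\lesssim\log(1/\delta)$ classes according to the dyadic number $n$ with $n/2<\#I\leq n$. Let $I_1<\cdots<I_r$ be one class. Then $r\leq C/\rho$ and $rn\leq2\#J$. With $h_0=(12rn)^{1/2}$ we have the pointwise bound
\[
\sum_m|f_{I_m}|^\tau\leq\sum_m\min(|f_{I_m}|,h_0)^\tau+\sum_h(2h)^\tau\nu_h.
\]
Here $h$ runs over the numbers $2^kh_0\leq n$ with $k\geq0$, of which there are $\lesssim\log(1/\delta)$. The first sum satisfies
\[
\int\Big(\sum_m\min(|f_{I_m}|,h_0)^\tau\Big)^{d^2}\leq r^{d^2}h_0^{2D-2}\sum_m\|f_{I_m}\|_2^2\lesssim\rho^{-C}X.
\]
For each $h$, Lemma \ref{Overlap} with $\eps^2$ in place of $\eps$ gives
\[
\int(h^\tau\nu_h)^{d^2}\lesssim\delta^{-\eps^2}(rn)^{D-1}\big(A(C\rho v)+1\big)E(J)\lesssim\delta^{-\eps^2}\big(A(C\rho v)+1\big)X.
\]
Summing over $h$ and over the classes costs a power of $\log(1/\delta)$. Together with the factor $\kappa^{-C}$ in Proposition \ref{Step}, this proves \eqref{Recursion}.

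We may assume that $\delta$ is so small that $C\kappa\leq\kappa^{1/2}$ and $C\rho\leq\rho^{1/2}$. Iterate \eqref{Recursion}, starting from $v=\delta^{-C}$. Along any branch of the iteration, $A$ vanishes after at most $C/\eps^2$ steps, and at most $C/\eps$ of these steps use the second term. The number of branches and the accumulated implied constants depend only on $d$ and $\eps$. Hence
\[
A(\delta^{-C})\lesssim\big(\delta^{-C\eps^2}\big)^{C/\eps}\delta^{-C\eps}\lesssim\delta^{-C\eps}.\qedhere
\]
\end{proof}

To pass from chains to curves we use a theorem of B\'ar\'any, Matou\v{s}ek and P\'or.

\begin{lemma}[\cite{BMP}]\label{BMPLemma}
For each $l\geq1$ there is a number $M(l)$ with the following property. Let $\g$ be a continuous curve in $\R^l$, defined on a compact interval, such that the preimage of every hyperplane has at most $l+1$ points. Then $\g$ can be subdivided into at most $M(l)$ convex curves.
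\end{lemma}

The case $l=1$ is the elementary fact that a continuous function taking each value at most twice has at most three intervals of monotonicity.

\begin{proof}[Proof of Theorem \ref{Main}]
If $\pi_{l+1}\g$ is convex, then $\pi_l\g$ satisfies the hypothesis of Lemma \ref{BMPLemma}. Applying the lemma for $l=d-1,\ldots,1$, we divide $\g$ into at most $C$ arcs on which all the curves $\pi_l\g$ are convex. On such an arc, $\Delta_l(\g(t_0),\ldots,\g(t_l))$ does not vanish for $t_0<\cdots<t_l$, so it has constant sign. After reflecting some coordinates,
\begin{equation}\label{Positive}
\Delta_l(\g(t_0),\ldots,\g(t_l))>0\qquad\text{for }1\leq l\leq d\text{ and }t_0<\cdots<t_l.
\end{equation}

At most $C$ of the intervals $I_j$ have a division point in their interior, and these are handled by the triangle inequality. We may therefore assume \eqref{Positive} on the whole curve. Number the intervals from left to right. By \eqref{Positive} and compactness, the sets $\conv\g(I_j)$ with $j$ of a fixed parity form a chain. Apply Lemma \ref{Buffer} with $T_j=B(0,\delta)$. It shows that the sets $\conv\g(I_j)+B(0,\delta)$, with $j$ in a fixed residue class modulo $4$, form a $\delta^d$-chain. The result now follows from Theorem \ref{ChainThm}.
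\end{proof}

\begin{proof}[Proof of Corollary \ref{Lattice}]
As above, we may assume \eqref{Positive}. On points of $A$ the determinants $\Delta_l$ are integers, so these points form an $R^{-1}$-chain. Balls of radius $R^{-C}$ around them form an $R^{-C}$-chain. Let $w\neq0$ be a Schwartz function with spectrum in $B(0,1)$. Apply Theorem \ref{ChainThm} to the functions $b_ye^{2\pi ix\cdot y}w(x/L)$, divide by $L^{d/p}$, and let $L\to\infty$. By periodicity, this proves the estimate for $p\leq2D$. For larger $p$, combine the case $p=2D$ with the pointwise bound $N^{1/2}(\sum|b_y|^2)^{1/2}$. The count of solutions is the case $b_y=1$, $p=2s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Sequences}]
Consider the lattice points $(n,\ldots,n^{d-1},a_n)$. For $l<d$, the determinant $\Delta_l$ is a Vandermonde determinant. For $l=d$, it is a Vandermonde determinant times a divided difference of $(a_n)$ of order $d$. The latter is a convex combination of divided differences at consecutive integers, so it is positive. The points therefore form an $R^{-C}$-chain, and the preceding proof applies.

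It follows that, for $s\geq D$, the system
\[
\sum_{i=1}^s(a_{n_i}-a_{m_i})=0,\qquad\sum_{i=1}^s(n_i^j-m_i^j)=k_j\quad(1\leq j\leq d-1)
\]
has at most $C(d,s,\eps)R^\eps N^{2s-D}$ solutions when $k=0$. For any other $k$, the number of solutions is a Fourier coefficient of the same non-negative function, so it obeys the same bound. Only $O_{d,s}(N^{D-d})$ vectors $k$ can occur. Summing over them gives the result.
\end{proof}

\end{document}
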